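\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\stwo}{{\bf S}^2}
\newcommand{\bthree}{{\bf B}^3}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
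\newcommand{\dd}{\,{\rm d}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\weakto}{\rightharpoonup}
\DeclareMathOperator{\sech}{sech}

\title[A nonstationary tangent map in dimension three]{A stable stationary harmonic map from $\bthree$ to $\stwo$ with a nonstationary tangent map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a stable stationary harmonic map from the three-dimensional ball into the round two-sphere, smooth away from the origin, whose unique tangent map at the origin is not stationary. Both dimensions are the smallest possible. The map is obtained by attaching a thin antiholomorphic bubble, along a single ray, to the cone over an unbalanced rational map. As a consequence, we determine the domain dimensions and the round spheres for which nonstationary tangent maps occur, with and without stability.
\end{abstract}

\maketitle

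\section{Introduction}

Let $\Omega\subset\R^n$ be open and let $N$ be a closed Riemannian manifold. A map $u\in W^{1,2}(\Omega,N)$ is \emph{weakly harmonic} if the energy $\int|\na u|^2$ is critical at $u$ for deformations of the values of $u$. It is \emph{stable} if the second variation for these deformations is nonnegative, and \emph{stationary} if the energy is critical for deformations of $\Omega$ as well.

For a stationary map, the monotonicity formula bounds the rescalings $u(x_0+\rho x)$ in $W^{1,2}_\loc$. Their weak limits along sequences $\rho_j\downarrow0$ are the \emph{tangent maps} at $x_0$. Tangent maps are weakly harmonic and homogeneous of degree zero. This paper concerns whether they inherit stationarity.

\subsection{Background}

They do whenever the rescalings converge strongly. This is the case for energy minimizers, by Schoen--Uhlenbeck~\cite{SU}; for targets without nonconstant harmonic two-spheres, by Lin~\cite{Lin}; and for stable stationary maps into round spheres of dimension at least three, by Hong--Wang~\cite{HW} (see also Hsu~\cite{Hsu}).

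In general, energy is lost on a rectifiable set of codimension two~\cite{Lin}, and the loss is accounted for by bubbles~\cite{LR,NV24}. The blow-up formula of Li--Tian~\cite{LT} states that the first variations of the weak limit and of the defect measure add up to zero. Ding--Li--Li~\cite{DLL} found a sequence of stationary maps $\bthree\to\stwo$ for which the two terms do not vanish separately, but that sequence does not arise by rescaling one map. Hardt--Lin--Poon~\cite{HLP} found a single stationary map $\bthree\to\stwo$ whose rescalings concentrate on a line; its tangent map is constant, and hence stationary. More recently, Jiang--Li--Yu~\cite{JLY} used bubbles of varying width, and a target metric adapted to the map, to disprove the codimension-three conjecture for the singular set.

The first nonstationary tangent map is due to S.~Li and Z.~Wang~\cite{LW}. Their domain has dimension $n\ge5$. Their target is a four-point blow-up of $\mathbb{CP}^1\times\mathbb{CP}^1$, with a K\"ahler metric designed for the purpose, and their singular set consists, for $n=5$, of a disk and four rays. Two of the five variables serve as the complex parameter of a degenerating family of holomorphic curves.

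\subsection{Main Theorem}

We show that neither the additional variables nor the special target is needed. Throughout, $\stwo$ is the round unit sphere, $e=(0,0,1)$, and $\ell=\{re:r\ge0\}$. We write $u_\rho(x)=u(\rho x)$.

\begin{theorem}\label{thm:main}
There is a stable stationary harmonic map $u\in W^{1,2}(\bthree,\stwo)$, smooth away from the origin, whose tangent map at the origin is unique and nonstationary.

More precisely, for every integer $k\ge12$ there are such a map $u$ and a holomorphic map $\gamma:\stwo\to\stwo$ of degree $2k$ for which $\phi(x)=\gamma(x/|x|)$ has the following properties.
\begin{enumerate}
\item $u_\rho\weakto\phi$ in $W^{1,2}_\loc(\R^3,\stwo)$ as $\rho\downarrow0$.
\item $|\na u_\rho|^2\dd x\weakto|\na\phi|^2\dd x+8\pi k\,\cH^1\llcorner\ell$ as Radon measures.
\item The inner variation \eqref{eq:inner} of $\phi$ is $\cD_\phi(Y)=8\pi k\,e\cdot Y(0)$.
\end{enumerate}
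\end{theorem}

The bound $k\ge12$ is only a convenience. The dimensions, on the other hand, are optimal, and the theorem settles the question for all round spheres and compact symmetric spaces.

\begin{corollary}\label{cor:range}
Let $n\ge2$ and $m\ge1$.
\begin{enumerate}
\item A stationary harmonic map from a domain in $\R^n$ to the round ${\bf S}^m$ with a nonstationary tangent map exists if and only if $n\ge3$ and $m\ge2$.
\item A stable such map exists if and only if $n\ge3$ and $m=2$.
\item If $N$ is a compact symmetric space, a stationary harmonic map from a domain in $\R^n$ to $N$ with a nonstationary tangent map exists if and only if $n\ge3$ and $N$ is not flat.
\end{enumerate}
\end{corollary}

We do not know whether every closed target that carries a nonconstant harmonic two-sphere admits such an example. Our proof uses the reflection symmetries of $\stwo$.

\begin{remark}\label{rem:LT}
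The introduction of \cite{LW} states, as a consequence of the blow-up formula in \cite{LT}, that tangent maps of stationary harmonic maps on three-dimensional domains are stationary. Theorem~\ref{thm:main} shows that this assertion, as formulated in \cite{LW}, is false. There is no conflict with the blow-up formula itself, which we verify for our example in Section~\ref{sec:defect}.
\end{remark}

\subsection{Strategy of the proof}

The cone over a harmonic sphere $\gamma$ is stationary exactly when
\[
 b(\gamma):=\int_{\stwo}\omega\,|d\gamma|^2\dd\omega
\]
vanishes. This criterion goes back to Hardt; see \cite[Section~2.2]{GGZ}. As in \cite{DLL,LW}, we cancel a nonzero $b(\gamma)$ against the contribution of a bubble. We take
\[
 \gamma(z)=\frac{(\mu z)^k}{1+(\mu z)^{2k}},\qquad b(\gamma)=-8\pi k\,e,
\]
for a suitable $\mu\in(0,1)$, and place a bubble of energy $8\pi k$ at $e$.

In dimension three, the degeneration has to take place along the radius, and the equation itself has to drive it. With $t=-\log|x|$, the harmonic map equation is an elliptic perturbation of the harmonic map heat flow on $\stwo$, as in Simon~\cite{Simon}. We therefore choose the bubble to be \emph{antiholomorphic}, with the phase for which its interaction energy with $\gamma$ is positive. Its angular width $\e$ then obeys $\dot\e\approx-c\,\e^{k-1}$, so that $\e\simeq t^{-1/(k-2)}$. This is the two-bubble rate of the equivariant heat flow found by Kim--Merle~\cite{KM}. Interactions between harmonic spheres of opposite orientations were analyzed by Topping~\cite{Topping} and Rupflin~\cite{Rupflin}.

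We pass to an exact solution by a Lyapunov--Schmidt reduction with modulated parameters, a method used for the heat flow in \cite{DdPW}. A dihedral symmetry leaves only three parameters. For large $k$, the width $\e$ decays so slowly that a fixed loss of powers of $\e$ is harmless, and ordinary $H^2$ estimates suffice. Stability follows from a weighted Bogomolny identity and Hardy's inequality.

\subsection{Organization}

Section~\ref{sec:prelim} contains a stationarity criterion and the weighted identity. Section~\ref{sec:family} studies the glued spheres. In Section~\ref{sec:construction} we construct the map and prove that it is stationary and stable. Section~\ref{sec:tangent} identifies the tangent map and proves the main results, and Section~\ref{sec:defect} describes the defect.

\section{Preliminaries}\label{sec:prelim}

\subsection{Harmonicity, stationarity and stability}

A map $u\in W^{1,2}(\Omega,\stwo)$ is weakly harmonic if $\Delta u+|\na u|^2u=0$ in distributions. It is then stationary if
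\begin{equation}\label{eq:inner}
 \cD_u(Y):=\int_\Omega\cS_{ij}\,\p_iY^j\dd x,\qquad
 \cS_{ij}=|\na u|^2\delta_{ij}-2\langle\p_iu,\p_ju\rangle,
\end{equation}
vanishes for all $Y\in C_c^\infty(\Omega,\R^n)$. It is stable if
\[
 \int_\Omega\big(|\na\xi|^2-|\na u|^2|\xi|^2\big)\dd x\ge0
\]
for all bounded $\xi\in W^{1,2}_0(\Omega,\R^3)$ with $\langle\xi,u\rangle=0$.

For $n=3$, put $w(t,\omega)=u(\mathrm e^{-t}\omega)$. We write $d$ for the differential on $\stwo$ and $|\na w|^2=|w_t|^2+|dw|^2$. Away from the origin, the equation becomes
\begin{equation}\label{eq:cyl}
 \cL w+|\na w|^2w=0,\qquad \cL:=\p_t^2-\p_t+\Delta_{\stwo}.
\end{equation}

\subsection{Isolated singularities and a stationarity criterion}

\begin{lemma}\label{lem:flux}
Let $u$ be a smooth harmonic map from a punctured closed ball about $0\in\R^3$ to $\stwo$. Suppose that, as $t\to\infty$, we have $\sup_{\stwo}|w_t|\to0$ and $|dw(t)|^2\dd\omega\weakto\nu$ as measures on $\stwo$. Then $u$ is a weakly harmonic $W^{1,2}$ map on the whole ball, and
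\[
 \cD_u(Y)=-Y(0)\cdot\int_{\stwo}\omega\dd\nu(\omega).
\]
In particular, the cone $\phi$ over a smooth harmonic sphere $\gamma$ satisfies $\cD_\phi(Y)=-b(\gamma)\cdot Y(0)$.
\end{lemma}

\begin{proof}
The integrals $\int_{\stwo}|\na w(t)|^2$ are bounded, so $\int_{|x|<r}|\na u|^2\le Cr$. Since $u$ is bounded and a point has zero capacity, $u$ is in $W^{1,2}$ and solves the equation across $0$.

The tensor $\cS$ is divergence free off the origin. With $r=\mathrm e^{-t}$, the divergence theorem gives
\[
 \int_{|x|>r}\cS_{ij}\p_iY^j\dd x
 =-\int_{\stwo}|dw|^2\,\omega\cdot Y(r\omega)\dd\omega
 +O\Big(\int_{\stwo}|w_t||\na w|\dd\omega\Big).
\]
Now let $t\to\infty$.
\end{proof}

\subsection{The second variation of maps between two-spheres}

We use the parametrization
\[
 \Pi:\C\cup\{\infty\}\to\stwo\subset\C\times\R,\qquad
 \Pi(z)=\frac{(2z,\,1-|z|^2)}{1+|z|^2},\qquad\Pi(0)=e,
\]
and regard maps on $\stwo$ as functions of $z=\mathrm e^{s+i\theta}$. The round metric is $\sech^2s\,(ds^2+d\theta^2)$. We set $\na_0=(\p_s,\p_\theta)$, and $\iint$ always denotes integration against $\dd s\dd\theta$. The inner product and norm of $L^2(\stwo)$ are $(\cdot,\cdot)$ and $\|\cdot\|$.

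Let $f:\stwo\to\stwo$ be smooth, with tension field $\tau(f)=\Delta_{\stwo}f+|df|^2f$. A field $\xi:\stwo\to\R^3$ is \emph{tangent along $f$} if $\langle\xi,f\rangle=0$. For such fields, put
\[
 Q_f(\xi)=\int_{\stwo}\big(|d\xi|^2-|df|^2|\xi|^2\big)\dd\omega
 =\iint\big(|\na_0\xi|^2-|\na_0f|^2|\xi|^2\big).
\]
Let $J\xi=f\times\xi$, let $D$ be the pullback connection, and set
\[
 A_\pm=\tfrac12|f_s\mp Jf_\theta|.
\]
Thus $A_-=0$ for holomorphic maps and $A_+=0$ for antiholomorphic maps. For $\chi\equiv\pm1$, the next lemma is the classical Bogomolny identity for the second variation; \emph{cf.}~\cite{SY}.

\begin{lemma}\label{lem:bog}
Let $\chi=\chi(s)$ be smooth, with $|\chi|\le1$ and $\chi'$ bounded. For smooth $\xi$ tangent along $f$,
\begin{align*}
 Q_f(\xi)\ge{}&\iint\Big(|D_s\xi+\chi JD_\theta\xi|^2+(1-\chi^2)|D_\theta\xi|^2+\chi'\langle\xi,JD_\theta\xi\rangle\Big)\\
 &-\iint\Big((1-\chi)A_+^2+(1+\chi)A_-^2+2A_+A_-\Big)|\xi|^2 .
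\end{align*}
Consequently, if $f$ is holomorphic (antiholomorphic), then $Q_f\ge0$ on tangent $H^1$ fields, and $Q_f(\xi)=0$ only if $\xi$ is a holomorphic (antiholomorphic) section of $f^*T\stwo$.
\end{lemma}

\begin{proof}
The linear map $\na_0f$ has operator norm $A_++A_-$ and determinant $A_+^2-A_-^2$. Hence
\begin{align*}
 Q_f(\xi)&=\iint\big(|D_s\xi|^2+|D_\theta\xi|^2-\langle J\xi,f_s\rangle^2-\langle J\xi,f_\theta\rangle^2\big)\\
 &\ge\iint\big(|D_s\xi|^2+|D_\theta\xi|^2-(A_++A_-)^2|\xi|^2\big).
\end{align*}
The curvature identity $[D_s,D_\theta]\xi=-(A_+^2-A_-^2)J\xi$ gives
\[
 2\langle D_s\xi,JD_\theta\xi\rangle
 =\p_s\langle\xi,JD_\theta\xi\rangle-\p_\theta\langle\xi,JD_s\xi\rangle-(A_+^2-A_-^2)|\xi|^2 .
\]
Multiply by $\chi$, integrate by parts, and expand $|D_s\xi+\chi JD_\theta\xi|^2$. There are no boundary terms, since $|D_\theta\xi|\le C\sech s$. The last assertion follows by taking $\chi\equiv\pm1$ and using density.
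\end{proof}

\section{A degenerating family of almost harmonic spheres}\label{sec:family}

\subsection{The glued family}

Fix $k\ge12$, a point $\alpha^*\in(0,\infty)^2$, and a closed disk $\cP\subset(0,\infty)^2$ centered at $\alpha^*$. Constants may depend on $k$ and $\cP$. For $\alpha\in\cP$ and small $\e>0$, write $p=(p_0,p_1,p_2)=(\log\e,\alpha_1,\alpha_2)$ and define
\begin{gather*}
 \gamma_\alpha=\Pi\Big(\frac{\alpha_1z^k}{1+\alpha_2z^{2k}}\Big),\qquad
 \beta_\e=\Pi\Big(-\frac{\e^k}{\bar z^k}\Big),\\
 U=U_p=\Pi(W),\qquad W=\frac{\alpha_1z^k}{1+\alpha_2z^{2k}}-\frac{\e^k}{\bar z^k},\qquad Z_j=\p_{p_j}U .
\end{gather*}
The maps $\gamma_\alpha$ and $\beta_\e$ have energies $16\pi k$ and $8\pi k$.

Write $v=(v',v_3)\in\C\times\R$. We call $v:\stwo\to\R^3$ \emph{symmetric} if
\[
 v(\mathrm e^{i\pi/k}z)=(-v'(z),v_3(z)),\qquad v(\bar z)=(\overline{v'(z)},v_3(z)).
\]
This is equivariance under a finite dihedral group of isometries. The maps $\gamma_\alpha$, $\beta_\e$, $U$, $Z_j$ and $\tau(U)$ are all symmetric.

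Our estimates involve the weights $g=\mathrm e^{-k|s|}$ and $g_\e=\mathrm e^{-k|s-p_0|}$. The triangle inequality gives
\begin{equation}\label{eq:weights}
 gg_\e\le\e^k,\qquad gg_\e\cosh^2s\le\e^{k-2}.
\end{equation}

\begin{lemma}\label{lem:basic}
For small $\e$, the map $U$ is smooth and has the following properties.
\begin{enumerate}
\item $|d^j\p_p^lU|\le C_{j,l}\,\e^{-j}$ for all $j,l\ge0$.
\item $A_++|Z_1|+|Z_2|\le Cg$, \ $A_-+|Z_0|\le Cg_\e$, \ and $|U'|+|\na_0U|\le C(g+g_\e)$.
\item $|\tau(U)|+|\p_p\tau(U)|\le Cgg_\e\cosh^2s\le C\e^{k-2}$.
\item Let $\e\to0$ while the last two parameters tend to $\alpha$. Locally smoothly in $(s,\theta)$, we have $U\to\gamma_\alpha$ and $Z_j\to\p_{\alpha_j}\gamma_\alpha$ for $j=1,2$. After the substitution $s\mapsto s+p_0$, we have $U\to\beta_1$ and $Z_0\to Z^\sharp:=\p_\e\beta_\e|_{\e=1}$. Moreover,
\[
 |dU|^2\dd\omega\weakto|d\gamma_\alpha|^2\dd\omega+8\pi k\,\boldsymbol\delta_e .
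\]
\end{enumerate}
\end{lemma}

\begin{proof}
The formula $F(\Pi(X),\Pi(Y))=\Pi(X+Y)$ defines a holomorphic map on $(\stwo\times\stwo)\setminus\{(-e,-e)\}$. It satisfies $F(e,\cdot)=F(\cdot,e)=\mathrm{id}$, and $U=F(\gamma_\alpha,\beta_\e)$. If $|z|\ge\e$, then $\beta_\e(z)$ lies in the closed northern hemisphere; if $|z|\le\e$, then $\gamma_\alpha(z)$ does. So $F$ is evaluated only on a fixed compact subset of its domain, where it is Lipschitz and all its derivatives are bounded.

The function $\gamma_\alpha-e$ and its derivatives in $(s,\theta,\alpha)$ are $O(g)$. The horizontal part of $\beta_\e$, and all derivatives of $\beta_\e$ of positive order in $(s,\theta,p_0)$, are $O(g_\e)$. Also $\beta_\e(z)=\beta_1(z/\e)$. The chain rule now gives (i), (ii) and the local convergence in (iv). For $A_\pm$ we use that $dF$ is complex linear, and for $U'$ that $|U-\beta_\e|\le C|\gamma_\alpha-e|$. The convergence of measures follows by dominated convergence on $\{s\ge p_0/2\}$ and, after translation, on $\{s\le p_0/2\}$.

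If either argument of $F(\gamma_\alpha,\beta_\e)$ is frozen, the resulting map is holomorphic or antiholomorphic, and hence harmonic. Only the mixed terms of the composition formula therefore survive:
\[
 \tau(U)=2\cosh^2s\sum_{i\in\{s,\theta\}}\na dF\big((\p_i\gamma_\alpha,0),(0,\p_i\beta_\e)\big).
\]
This identity and its $p$-derivative give (iii).
\end{proof}

\subsection{The interaction}

Let $G_{ij}=(Z_i,Z_j)$ for $0\le i,j\le2$. For a field $f$, let $(f,Z)\in\R^3$ be the vector with entries $(f,Z_j)$.

\begin{lemma}\label{lem:interaction}
For small $\e$ we have $|G^{-1}|\le C\e^{-2}$. The vector $V(p)=G^{-1}(\tau(U),Z)$ satisfies, uniformly in $\alpha\in\cP$ as $\e\to0$,
\[
 V_0=-(\kappa\alpha_1+o(1))\,\e^{k-2},\qquad|V_1|+|V_2|\le C\e^k,\qquad
 \kappa:=\frac{k^2}{\pi}\sin\frac\pi k .
\]
\end{lemma}

\begin{proof}
For $j=1,2$, Lemma~\ref{lem:basic} and \eqref{eq:weights} give $|G_{0j}|+|(\tau(U),Z_j)|\le C\e^k$. The block $(G_{ij})_{i,j\ge1}$ approaches the Gram matrix of $\p_{\alpha_1}\gamma_\alpha$ and $\p_{\alpha_2}\gamma_\alpha$, which is positive definite.

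For the two remaining entries we substitute $z=\e\zeta$ and use dominated convergence. The majorants are
\[
 \e^{-2}|Z_0|^2\sech^2s\le C\mathrm e^{2(s-p_0)}g_\e^2,\qquad
 \e^{-k}|\tau(U)||Z_0|\sech^2s\le Cg_\e .
\]
Let $\dd A$ be Lebesgue measure on $\C$. Since $\p_{p_0}W=-k\bar\zeta^{-k}$ and $W\to-\bar\zeta^{-k}$,
\[
 \e^{-2}G_{00}\longrightarrow16k^2\int_\C\frac{|\zeta|^{2k}}{(1+|\zeta|^{2k})^2}\dd A=\frac{16\pi^2}{\sin(\pi/k)} .
\]
Because $W_{z\bar z}=0$, the coordinate expression of the tension field gives
\[
 \langle\tau(U),Z_0\rangle\dd\omega
 =-32\,\frac{\operatorname{Re}\big(\overline W\,W_zW_{\bar z}\,\overline{\p_{p_0}W}\big)}{(1+|W|^2)^3}\dd A(z).
\]
For fixed $\zeta\ne0$ we have $W_z=k\alpha_1\e^{k-1}\zeta^{k-1}(1+o(1))$ and $W_{\bar z}=k\e^{-1}\bar\zeta^{-k-1}$. Therefore
\[
 \e^{-k}(\tau(U),Z_0)=-32k^3\alpha_1\int_\C\frac{|\zeta|^{4k-2}}{(1+|\zeta|^{2k})^3}\dd A+o(1)=-16\pi k^2\alpha_1+o(1).
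\]
These estimates give the bound on $G^{-1}$, and hence $|V|\le C\e^{k-2}$. The last two rows of the system $GV=(\tau(U),Z)$ then give the bound on $V_1$ and $V_2$, and the first row gives the formula for $V_0$.
\end{proof}

\subsection{Coercivity in the symmetric class}

\begin{proposition}\label{prop:coercive}
There is $c>0$ such that, for all small $\e$ and all $\alpha\in\cP$,
\[
 Q_U(v)\ge c\,\|v\|_{H^1(\stwo)}^2
\]
whenever $v\in H^1(\stwo,\R^3)$ is symmetric, tangent along $U$, and satisfies $(v,Z)=0$.
\end{proposition}

\begin{proof}
We first find the symmetric null fields of the two limiting maps. By Lemma~\ref{lem:bog}, a null field of $Q_{\gamma_\alpha}$ is a holomorphic section. In the target coordinate $\Pi^{-1}$ it equals
\[
 \frac{q(z)}{(1+\alpha_2z^{2k})^2},
\]
where $q$ is a polynomial of degree at most $4k$. Symmetry forces $q$ to be a real combination of $z^k$ and $z^{3k}$. So the symmetric null fields are spanned by $\p_{\alpha_1}\gamma_\alpha$ and $\p_{\alpha_2}\gamma_\alpha$. Likewise, a null field of $Q_{\beta_1}$ equals $q(\bar z)/\bar z^{2k}$ with $\deg q\le2k$, and the symmetric ones are the real multiples of $Z^\sharp$.

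Next, put $\|v\|_*^2=\iint(|\na_0v|^2+|v|^2)\ge\|v\|^2_{H^1(\stwo)}$. By symmetry, $v'$ has mean zero on each circle $\{s=\mathrm{const}\}$, so $\iint|v'|^2\le\iint|v_\theta|^2$. Tangency gives $|v_3U_3|\le|v'|$, and hence $v_3^2\le|v'|^2+|U'|^2|v|^2$. With Lemma~\ref{lem:basic}(ii), we obtain
\begin{equation}\label{eq:garding}
 \|v\|_*^2\le3Q_U(v)+C\iint(g^2+g_\e^2)|v|^2<\infty .
\end{equation}

If the proposition fails, there are parameters with $\e_n\to0$ and $\alpha^{(n)}\to\alpha$, and fields $v_n$ as in the statement, such that
\[
 \|v_n\|_*=1,\qquad\limsup_nQ_{U_n}(v_n)\le0 .
\]
Along a subsequence, $v_n\weakto v^\flat$ and $v_n(\cdot+\log\e_n,\cdot)\weakto v^\sharp$, weakly in $\|\cdot\|_*$ and strongly in $L^2_\loc$. The limits belong to $H^1(\stwo)$, are symmetric, and are tangent along $\gamma_\alpha$ and $\beta_1$ respectively. The exponential decay of the weights gives
\begin{align*}
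 \iint(g^2+g_{\e_n}^2)|v_n|^2&\to\iint g^2\big(|v^\flat|^2+|v^\sharp|^2\big),\\
 \iint|\na_0U_n|^2|v_n|^2&\to\iint\big(|\na_0\gamma_\alpha|^2|v^\flat|^2+|\na_0\beta_1|^2|v^\sharp|^2\big).
\end{align*}
By the first limit and \eqref{eq:garding}, $v^\flat$ and $v^\sharp$ do not both vanish. By the second limit and lower semicontinuity on two disjoint regions, $Q_{\gamma_\alpha}(v^\flat)+Q_{\beta_1}(v^\sharp)\le0$. Both forms are nonnegative, so $v^\flat$ and $v^\sharp$ are null fields.

For $j=1,2$, the fields $Z_j\sech^2s$ converge in $L^2(\dd s\dd\theta)$ to $\p_{\alpha_j}\gamma_\alpha\sech^2s$. Hence $(v^\flat,\p_{\alpha_j}\gamma_\alpha)=0$, and $v^\flat=0$. The translates of $\e_n^{-2}Z_0\sech^2s$ are bounded by $C\mathrm e^{2s-k|s|}$ and converge in $L^2(\dd s\dd\theta)$ to $4\mathrm e^{2s}Z^\sharp$. Hence $\iint\mathrm e^{2s}\langle v^\sharp,Z^\sharp\rangle=0$, and $v^\sharp=0$. This is a contradiction.
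\end{proof}

\section{Construction of the stationary map}\label{sec:construction}

For large $T$, let $\cC=(T,\infty)\times\stwo$. For $t\ge T$, let $I_t=(t,t+1)$ and $\cC_t=I_t\times\stwo$. Local function spaces are taken up to the boundary $\{t=T\}$, and all constants are independent of $T$. Put
\[
 \delta=\frac1{k-2}\le\frac1{10},\qquad\sigma=(k-2)\kappa\alpha_1^*.
\]

We describe the width through $y=\e^{2-k}$, so that $p_0=-\delta\log y$. A path $(y,\alpha)\in H^2_\loc([T,\infty),\R^3)$ is \emph{admissible} if $y(T)=\sigma T$ and, for all $t\ge T$,
\begin{equation}\label{eq:admissible}
\begin{gathered}
 |\dot y(t)-\sigma|\le\sigma/2,\qquad\|\ddot y\|_{L^2(I_t)}\le1,\\
 |\alpha(t)-\alpha^*|\le t^{-\delta/2},\qquad|\dot\alpha(t)|\le t^{-1},\qquad\|\ddot\alpha\|_{L^2(I_t)}\le t^{-1}.
\end{gathered}
\end{equation}
For large $T$, the results of Section~\ref{sec:family} apply at every $p(t)$, and
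\begin{equation}\label{eq:path}
 C^{-1}t^{-\delta}\le\e(t)\le Ct^{-\delta},\qquad|\dot p(t)|+\|\ddot p\|_{L^2(I_t)}\le Ct^{-1}.
\end{equation}
From now on $U$, $Z_j$ and $G$ are evaluated at $p(t)$. Let $P$ be the orthogonal projection onto $U^\perp$, and define
\[
 Lv=-P\cL v-|dU|^2v .
\]

\subsection{The linear problem}

\begin{proposition}\label{prop:linear}
Fix an admissible path. Let $f$ be symmetric and tangent along $U$, with $\|f\|_{L^2(\cC_t)}\le M/t$ for all $t\ge T$. There is a unique pair consisting of a symmetric field $v\in H_0^1(\cC)\cap H^2_\loc$ and a function $c\in L^2_\loc([T,\infty),\R^3)$ such that
\begin{equation}\label{eq:linear}
 Lv=f+\sum_jc_jZ_j,\qquad\langle v,U\rangle=0,\qquad(v(t),Z)=0 .
\end{equation}
It satisfies
\[
 \|v\|_{H^2(\cC_t)}\le CMt^{-1+2\delta},\qquad
 \big\|c+G^{-1}(f,Z)\big\|_{L^2(I_t)}\le CMt^{-2+2\delta}.
\]
\end{proposition}

\begin{proof}
Let $\mathcal X$ be the closed subspace of $H^1_0(\cC,\R^3)$ consisting of the symmetric fields that satisfy the two constraints in \eqref{eq:linear}. Define
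\[
 \mathcal B(v,\varphi)=\int_T^\infty\big[(v_t,\varphi_t)+(v_t,\varphi)+Q_U(v,\varphi)\big]\dd t .
\]
On each slice of an element of $\mathcal X$, Proposition~\ref{prop:coercive} and the definition of $Q_U$ give $c\|v\|_{H^1}^2\le Q_U(v)\le\|v\|_{H^1}^2$. Also $\int(v_t,v)\dd t=0$. So $\mathcal B$ is bounded and coercive on $\mathcal X$. Since $f\in L^2(\cC)$, the Lax--Milgram theorem gives a unique $v\in\mathcal X$ with
\[
 \mathcal B(v,\varphi)=\int_T^\infty(f,\varphi)\dd t\qquad\text{for all }\varphi\in\mathcal X .
\]
Any solution of \eqref{eq:linear} satisfies this identity, which proves uniqueness.

\emph{Decay.} Fix $t_0\ge T$ and take $\varphi=\varrho v$, where $\varrho=\mathrm e^{-\eta|t-t_0|}$. Then
\[
 \int\varrho\big[\|v_t\|^2+Q_U(v)\big]\dd t+\int\dot\varrho\big[(v_t,v)-\tfrac12\|v\|^2\big]\dd t=\int\varrho\,(f,v)\dd t .
\]
For a small fixed $\eta>0$, the second integral is absorbed by the first. Since $\int\varrho\|f\|^2\dd t\le CM^2t_0^{-2}$, we conclude that
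\begin{equation}\label{eq:H1}
 \|v\|_{H^1(\cC_t)}+\sup_{t'\in I_t}\|v(t')\|\le CM/t .
\end{equation}

\emph{The multipliers.} Differentiating the definition of $\tau(U)$ gives $Q_U(v,Z_j)=-(v,\p_{p_j}\tau(U))$. Differentiating the constraint gives $(v_t,Z_j)=-(v,\dot Z_j)$. For $a\in H_0^1(T,\infty)$ with bounded support, an integration by parts therefore yields $\mathcal B(v,aZ_j)=\int a\Lambda_j\dd t$, where
\[
 \Lambda_j=2(v_t,\dot Z_j)+\big(v,\ \ddot Z_j-\dot Z_j-\p_{p_j}\tau(U)\big).
\]
By Lemma~\ref{lem:basic}, \eqref{eq:path} and \eqref{eq:H1}, we have $\|\Lambda\|_{L^2(I_t)}\le CMt^{-2}$. Set
\[
 c=G^{-1}\big(\Lambda-(f,Z)\big).
\]
The stated bound on $c$ follows from $|G^{-1}|\le Ct^{2\delta}$.

Let $\varphi\in H_0^1(\cC)$ be symmetric and tangent along $U$, with bounded support. With $(a_j)=G^{-1}(\varphi,Z)$, we have $\varphi-\sum a_jZ_j\in\mathcal X$. Testing with this field gives
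\[
 \mathcal B(v,\varphi)=\int\Big(f+\sum_jc_jZ_j,\ \varphi\Big)\dd t .
\]
Averaging over the dihedral group removes the symmetry assumption on $\varphi$. Thus \eqref{eq:linear} holds weakly.

\emph{Second derivatives.} The field $\sum_j(G^{-1}(f,Z))_jZ_j$ is an $L^2(\stwo)$-orthogonal projection of $f$. Hence $\|\sum c_jZ_j\|_{L^2(\cC_t)}\le CM/t$. The tangential part of $\cL v$ is given by \eqref{eq:linear}, and its normal part is obtained by differentiating $\langle v,U\rangle=0$. In distributions,
\[
 \cL v=-|dU|^2v-f-\sum_jc_jZ_j-\big(2\na v\cdot\na U+\langle v,\cL U\rangle\big)U .
\]
We have
\begin{equation}\label{eq:LU}
 |\na U|\le C\e^{-1},\qquad|\cL U|\le C(\e^{-2}+|\ddot p|).
\end{equation}
Together with \eqref{eq:H1}, this gives $\|\cL v\|_{L^2(\cC_t)}\le CMt^{-1+2\delta}$. The interior and Dirichlet boundary $H^2$ estimates for the fixed operator $\cL$ complete the proof.
\end{proof}

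\subsection{The nonlinear problem}

\begin{proposition}\label{prop:existence}
For every $\alpha^*\in(0,\infty)^2$ and all large $T$, there are an admissible path with $\dot y\to\sigma$ and a smooth solution $w:\cC\to\stwo$ of \eqref{eq:cyl} such that, for $t\ge T+1$,
\begin{equation}\label{eq:close}
 |w-U|\le Ct^{-3/4},\qquad|w_t|+|dw-dU|\le Ct^{-1/2+\delta}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\cK$ be the set of triples $(y,\alpha,v)$ in which $(y,\alpha)$ is admissible and $v:\cC\to\R^3$ is symmetric, with
\[
 \|v\|_{H^2(\cC_t)}\le t^{-3/4}\qquad\text{for all }t\ge T .
\]
We do not require $v$ to be tangent. The set $\cK$ is convex and contains $(\sigma t,\alpha^*,0)$. Since $\cC$ is three-dimensional, $H^2(\cC_t)$ embeds compactly in $C^0\cap W^{1,4}$. Hence $\cK$ is compact in the topology of locally uniform convergence.

\emph{Step 1: the equation.} For $(y,\alpha,v)\in\cK$, put
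\[
 h=\sqrt{1-|v|^2}-1,\qquad w=(1+h)U+v,
\]
and
\[
 \mathcal N=P\Big[h\,\cL U+\sum_{i,j}\dot p_i\dot p_j\,\p_{p_i}\p_{p_j}U+2\na h\cdot\na U+\big(|\na w|^2-|dU|^2\big)v\Big].
\]
If $\langle v,U\rangle=0$, then $|w|=1$, and the product rule gives
\begin{equation}\label{eq:expand}
 P\big(\cL w+|\na w|^2w\big)=-Lv+\tau(U)+\mathcal N+\sum_j(\ddot p_j-\dot p_j)Z_j .
\end{equation}
For every element of $\cK$, \eqref{eq:LU} implies
\[
 |\mathcal N|\le C\Big(|\dot p|^2+(\e^{-2}+|\ddot p|)|v|^2+\e^{-1}|v||\na v|+|v||\na v|^2\Big).
\]
By \eqref{eq:path} and the Sobolev embedding,
\begin{equation}\label{eq:N}
 \|\mathcal N\|_{L^2(\cC_t)}\le Ct^{-3/2+2\delta}.
\end{equation}

\emph{Step 2: a self-map of $\cK$.} The field $f=\tau(U)+\mathcal N$ is symmetric and tangent along $U$. By Lemma~\ref{lem:basic}(iii) and \eqref{eq:N}, it satisfies $\|f\|_{L^2(\cC_t)}\le C/t$. Let $(\tilde v,c)$ be the corresponding solution from Proposition~\ref{prop:linear}. Then
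\begin{equation}\label{eq:output}
 \|\tilde v\|_{H^2(\cC_t)}\le Ct^{-4/5},\qquad
 \|c+V(p)\|_{L^2(I_t)}\le Ct^{-3/2+4\delta}\le Ct^{-11/10}.
\end{equation}
In view of \eqref{eq:expand}, we want $\ddot p-\dot p=c$. In terms of $(y,\alpha)$ this reads
\[
 \ddot y-\dot y=\Phi:=-(k-2)yc_0+\frac{\dot y^2}{y},\qquad
 \ddot\alpha-\dot\alpha=\Psi:=(c_1,c_2).
\]
Lemma~\ref{lem:interaction} and \eqref{eq:output} give
\begin{equation}\label{eq:forcing}
 \|\Phi+\sigma\|_{L^2(I_t)}=o(1),\qquad\|\Psi\|_{L^2(I_t)}\le Ct^{-1-\delta}.
\end{equation}
Here $o(1)\to0$ as $t\to\infty$, uniformly in $T\le t$ and in the element of $\cK$.

Define $\mathcal Iq(t)=-\int_t^\infty\mathrm e^{t-t'}q(t')\dd t'$. Then $(\mathcal Iq)^{\displaystyle\cdot}-\mathcal Iq=q$, $\mathcal I(-\sigma)=\sigma$, and $|\mathcal Iq(t)|\le C\sup_{t'\ge t}\|q\|_{L^2(I_{t'})}$. Set
\[
 \tilde y(t)=\sigma T+\int_T^t\mathcal I\Phi,\qquad
 \tilde\alpha(t)=\alpha^*-\int_t^\infty\mathcal I\Psi .
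\]
By \eqref{eq:forcing},
\begin{gather*}
 |\dot{\tilde y}-\sigma|+\|\ddot{\tilde y}\|_{L^2(I_t)}=o(1),\\
 |\dot{\tilde\alpha}|+\|\ddot{\tilde\alpha}\|_{L^2(I_t)}\le Ct^{-1-\delta},\qquad
 |\tilde\alpha-\alpha^*|\le Ct^{-\delta}.
\end{gather*}
These bounds and the first bound in \eqref{eq:output} improve on those defining $\cK$ when $T$ is large. Thus $\mathcal T(y,\alpha,v)=(\tilde y,\tilde\alpha,\tilde v)$ maps $\cK$ into itself.

\emph{Step 3: a fixed point.} Suppose that a sequence converges in $\cK$. Then $p_n\to p$ in $C^1_\loc$, $\ddot p_n\weakto\ddot p$ in $L^2_\loc$, and $v_n\to v$ in $C^0_\loc\cap W^{1,4}_\loc$. The term $\mathcal N$ is affine in $\ddot p$, at most quadratic in $\na v$, and free of second derivatives of $v$. Hence $f_n\weakto f$ in $L^2_\loc$.

The solutions $(\tilde v_n,c^{(n)})$ are bounded in $H^2_\loc\times L^2_\loc$. Any weak subsequential limit solves \eqref{eq:linear} for the limiting data, and its first component lies in $H_0^1(\cC)$ by \eqref{eq:output}. By uniqueness, the limit is $(\tilde v,c)$. The bounds \eqref{eq:forcing} control the tails of the integrals defining $\tilde y_n$ and $\tilde\alpha_n$, so these functions converge as well. Hence $\mathcal T$ is continuous, and the Schauder--Tychonoff theorem provides a fixed point.

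At the fixed point, $\dot y\to\sigma$, the field $v$ is tangent along $U$, and the right side of \eqref{eq:expand} vanishes. The vector $\cL w+|\na w|^2w$ is therefore parallel to $U$. It is orthogonal to $w$ because $|w|=1$, and $\langle U,w\rangle>0$. So it is zero. Since $w\in H^2_\loc\subset W^{1,6}_\loc$, elliptic bootstrapping shows that $w$ is smooth in $\cC$.

\emph{Step 4: the estimates.} The first bound in \eqref{eq:close} follows from the Sobolev embedding. Fix $t_0\ge T+1$, let $\e=\e(t_0)$, and set $\varphi=w-U_{p(t_0)}$. By \eqref{eq:path}, $|\varphi|\le Ct_0^{-3/4}$ for $|t-t_0|\le1$. By Lemma~\ref{lem:basic}(i), the oscillation of $w$ on balls of radius $c\e$ centered on $\{t=t_0\}$ is then as small as we please, if $c$ is small and $T$ is large.

A smooth harmonic map whose image on a Euclidean ball of radius $r$ has sufficiently small diameter has $j$th derivatives bounded by $C_jr^{-j}$ on the concentric half ball~\cite{GH}. We apply this to $x\mapsto w(t_0-\log|x|,x/|x|)$ near the unit sphere. It gives $|\na^3\varphi|\le C\e^{-3}$ within distance $c'\e$ of $\{t=t_0\}$. Interpolation on balls of radius $c'\e$ yields, at $t=t_0$,
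\[
 |\na\varphi|\le C\e^{-1}\big(t_0^{-3/4}\big)^{2/3}\le Ct_0^{-1/2+\delta}.
\]
Since $\varphi_t=w_t$, this is the second bound in \eqref{eq:close}.
\end{proof}

\subsection{Stationarity}

We now choose $\alpha^*$.

\begin{lemma}\label{lem:balance}
There is $\mu\in(0,1)$ such that $\alpha^*=(\mu^k,\mu^{2k})$ satisfies $b(\gamma_{\alpha^*})=-8\pi k\,e$.
\end{lemma}

\begin{proof}
For $\alpha=(\mu^k,\mu^{2k})$ we have $\gamma_\alpha(z)=\gamma_{(1,1)}(\mu z)$. By symmetry, $b(\gamma_\alpha)$ is a multiple of $e$. By conformal invariance,
\[
 e\cdot b(\gamma_\alpha)=\int_{\stwo}\frac{\mu^2-|z|^2}{\mu^2+|z|^2}\,|d\gamma_{(1,1)}|^2\dd\omega .
\]
This is continuous in $\mu$. It vanishes at $\mu=1$, because $\gamma_{(1,1)}(1/z)=\gamma_{(1,1)}(z)$, and it tends to $-16\pi k$ as $\mu\downarrow0$. The intermediate value theorem applies.
\end{proof}

Fix this $\alpha^*$ and write $\gamma=\gamma_{\alpha^*}$. Let $w$ be given by Proposition~\ref{prop:existence}, and define
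\[
 u(x)=w\big(-\log|x|,\ x/|x|\big),\qquad0<|x|\le\mathrm e^{-T-1}.
\]

\begin{theorem}\label{thm:stationary}
The map $u$ is a stationary harmonic map on $\{|x|<\mathrm e^{-T-1}\}$.
\end{theorem}

\begin{proof}
By \eqref{eq:close} and \eqref{eq:LU}, we have $|w_t|\to0$ uniformly and $\big||dw|^2-|dU|^2\big|\le Ct^{-1/2+2\delta}\to0$. Lemma~\ref{lem:basic}(iv) therefore gives
\begin{equation}\label{eq:nu}
 |dw(t)|^2\dd\omega\weakto\nu:=|d\gamma|^2\dd\omega+8\pi k\,\boldsymbol\delta_e .
\end{equation}
We have $\int\omega\dd\nu=b(\gamma)+8\pi k\,e=0$, so Lemma~\ref{lem:flux} completes the proof.
\end{proof}

\subsection{Stability}

No symmetry is imposed on the variations in this subsection.

\begin{lemma}\label{lem:spectrum}
For every $\eta>0$ and all sufficiently large $t$, we have $Q_{w(t)}(\xi)\ge-\eta\|\xi\|^2$ for every $\xi\in H^1(\stwo,\R^3)$ tangent along $w(t)$.
\end{lemma}

\begin{proof}
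By density, we may assume that $\xi$ is smooth. We apply Lemma~\ref{lem:bog} with $f=w(t)$. By \eqref{eq:close} and Lemma~\ref{lem:basic},
\[
 A_+\le C\big(g+t^{-1/2+\delta}\sech s\big),\qquad
 A_-\le C\big(g_\e+t^{-1/2+\delta}\sech s\big).
\]
Using \eqref{eq:weights}, $g\cosh s\le1$ and $g_\e\cosh s\le\e^{-1}$, we obtain $A_+A_-=o(1)\sech^2s$ as $t\to\infty$.

On the circle $\{s=\mathrm{const}\}$, the operator $JD_\theta$ is self-adjoint. Its spectrum is $\Z+\vartheta(s)$, where $|\vartheta|\le\frac12$ and $2\pi\vartheta$ is, up to sign, the holonomy angle of the loop $\theta\mapsto f(s,\theta)$. The holonomy of a short loop is the signed area it encloses. So $|\vartheta|$ is at most a constant times the squared length of the loop, and
\[
 |\vartheta|\le C(g^2+g_\e^2)+o(1)\sech^2s .
\]

Fix $K\ge1$. Choose $S>K$ and a smooth function $\psi$ such that
\[
 0\le\psi'\le\mathrm e^{-3K},\qquad\psi=-K\ \text{ on }(-\infty,-S],\qquad\psi=K\ \text{ on }[-K,\infty).
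\]
Take $\chi=\tanh(s+\psi)$, so that $\chi'=(1+\psi')(1-\chi^2)$. Every $\lambda\in\Z+\vartheta$ satisfies
\[
 \lambda^2+(1+\psi')\lambda\ge-|\vartheta|-2\psi' .
\]
Indeed, the left side is nonnegative unless $-2<\lambda<0$, and $\lambda(\lambda+1)\ge-\operatorname{dist}(\lambda,\Z)$ for all real $\lambda$. We expand $\xi$ in eigenfunctions on each circle and use $1-\chi^2\le2(1\pm\chi)$. Lemma~\ref{lem:bog} then gives
\[
 Q_f(\xi)\ge-\int_{\stwo}\big(CE(s)+o(1)\big)|\xi|^2\dd\omega,
\]
where $C$ is independent of $K$ and
\[
 E=\Big[(1-\chi^2)\psi'+(1-\chi)g^2+(1+\chi)g_\e^2\Big]\cosh^2s .
\]

We estimate the three terms of $E$. Since $\cosh s\le\mathrm e^K\cosh(s+\psi)$, the first is at most $\mathrm e^{-K}$. Since $1-\chi\le2\mathrm e^{-2(s+\psi)}$, the second is at most $2\mathrm e^{-2\psi-(2k-4)|s|}$. This is at most $2\mathrm e^{-2K}$, both for $s\ge-K$ and for $s\le-K$. Since $1+\chi\le2\mathrm e^{2(s+\psi)}$, the third is at most $2\mathrm e^{-2K}$ for $s\le-S$. For $s\ge-S$ and large $t$, it is at most $C_S\,\e^{2k}$.

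Thus $E\le5\mathrm e^{-K}+o(1)$. We choose first $K$ and then $t$ large.
\end{proof}

\begin{theorem}\label{thm:stable}
The map $u$ is stable on a sufficiently small ball about the origin.
\end{theorem}

\begin{proof}
On a small enough ball, Lemma~\ref{lem:spectrum} holds on every sphere with $\eta=\frac18$, and $|w_t|^2\le\frac18$. Let $\xi\in W_0^{1,2}$ be bounded and tangent along $u$. Integrating in polar coordinates, we obtain
\[
 \int\big(|\na\xi|^2-|\na u|^2|\xi|^2\big)\dd x
 \ge\int\Big(|\p_r\xi|^2-\frac{|\xi|^2}{4|x|^2}\Big)\dd x .
\]
The right side is nonnegative by Hardy's inequality in $\R^3$.
\end{proof}

\section{Blow-up and the nonstationary tangent}\label{sec:tangent}

Let $\phi(x)=\gamma(x/|x|)$.

\begin{proposition}\label{prop:tangent}
As $\rho\downarrow0$, we have $u_\rho\weakto\phi$ in $W^{1,2}_\loc(\R^3,\stwo)$ and
\[
 |\na u_\rho|^2\dd x\weakto|\na\phi|^2\dd x+8\pi k\,\cH^1\llcorner\ell .
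\]
\end{proposition}

\begin{proof}
We have $u_\rho(r\omega)=w(t,\omega)$ with $t=-\log(\rho r)$. By \eqref{eq:close} and Lemma~\ref{lem:basic}(iv), $u_\rho\to\phi$ pointwise off the line $\R e$. Moreover,
\[
 |\na u_\rho|^2\dd x=|\na w(t,\omega)|^2\dd r\dd\omega .
\]
The spherical energies $\int_{\stwo}|\na w(t)|^2$ are bounded. So the maps $u_\rho$ are bounded in $W^{1,2}_\loc$, and the whole family converges weakly to $\phi$. By \eqref{eq:nu} and dominated convergence in $r$, the energy measures converge to $\dd r\otimes\nu$. This is the stated limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:stationary} and~\ref{thm:stable}, $u$ is stationary and stable on a small ball, which we dilate to $\bthree$. It is smooth away from the origin. Proposition~\ref{prop:tangent} gives (i), (ii) and the uniqueness of the tangent map. Finally, Lemmas~\ref{lem:flux} and~\ref{lem:balance} give
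\[
 \cD_\phi(Y)=-b(\gamma)\cdot Y(0)=8\pi k\,e\cdot Y(0).
\]
This proves (iii) and shows that $\phi$ is not stationary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
For $n\ge3$, set $\tilde u(x,x')=u(x)$ on $\bthree\times{\bf B}^{n-3}$. Integration over the slices $\{x'=\mathrm{const}\}$ shows that $\tilde u$ is weakly harmonic, stationary and stable. For stationarity, the additional term $|\na u|^2\operatorname{div}_{x'}Y$ integrates to zero in $x'$. At each point $(0,x')$, the tangent map is $\tilde\phi(x,x')=\phi(x)$, and
\[
 \cD_{\tilde\phi}(Y)=8\pi k\int_{\R^{n-3}}Y^3(0,x')\dd x' .
\]
This proves existence in (ii).

Let $\iota:\stwo\to N$ be a totally geodesic homothetic immersion. Composition with $\iota$ preserves weak harmonicity and weak convergence, and multiplies the stress tensor by a positive constant. So $\iota\circ\tilde u$ is stationary and has the nonstationary tangent map $\iota\circ\tilde\phi$. Such an $\iota$ exists for $N={\bf S}^m$ with $m\ge2$. It also exists for every nonflat compact symmetric space. Indeed, the universal cover then has a compact irreducible factor, and by Helgason~\cite{Helgason} this factor contains a totally geodesic round sphere of dimension at least two. This proves existence in (i) and (iii).

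For the converse statements, note that stationarity passes to strong $W^{1,2}_\loc$ limits. If $n=2$, weakly harmonic maps are smooth~\cite{Helein}, so tangent maps are constant. If the target is flat, in particular if $m=1$, it carries no nonconstant harmonic two-sphere. Bounded sequences of stationary harmonic maps are then precompact in $W^{1,2}_\loc$ by Lin~\cite{Lin}. The same precompactness holds for stable stationary maps into ${\bf S}^m$, $m\ge3$, by Hong--Wang~\cite{HW}.
\end{proof}

\section{The geometry of the defect}\label{sec:defect}

By Proposition~\ref{prop:tangent}, the defect measure is carried by the single ray $\ell$. Its density $8\pi k$ is the energy of $\beta_1$, in agreement with the energy identity~\cite{LR,NV24}. Since $\dot y\to\sigma$, the bubble at distance $r$ from the origin has width
\[
 r\,\e(-\log r)=(1+o(1))\,r\,\big(\sigma\log(1/r)\big)^{-1/(k-2)} .
\]

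The weighted ray has first variation
\[
 8\pi k\int_\ell\operatorname{div}_\ell Y\dd\cH^1
 =8\pi k\int_0^\infty\frac{d}{dr}Y^3(re)\dd r=-8\pi k\,e\cdot Y(0).
\]
Adding Theorem~\ref{thm:main}(iii), we obtain
\[
 \cD_\phi(Y)+8\pi k\int_\ell\operatorname{div}_\ell Y\dd\cH^1=0 .
\]
This is the blow-up formula of Li--Tian~\cite{LT} for our example. It requires the two forces at the origin to cancel, but it does not require either of them to vanish, even in dimension three.

\begin{remark}
The product $\tilde u$ has an $(n-3)$-dimensional set of points at which no tangent map is stationary. This is the largest possible dimension for any stationary harmonic map. Indeed, a tangent map that is invariant under an $(n-2)$-dimensional space of translations is constant, because it is homogeneous and has locally finite energy. The set in question therefore lies in the $(n-3)$th singular stratum, which is countably $(n-3)$-rectifiable by Naber--Valtorta~\cite{NV17}.
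\end{remark}

\end{document}
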